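# Generic growth of Sobolev norms for the Gross–Pitaevskii equation in a harmonic trap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the unforced defocusing cubic Schrödinger equation with harmonic potential in dimensions two and three. For every $s>1$, a dense $G_\delta$ set of data in the harmonic Sobolev space $\mathcal H^s$ gives solutions with unbounded $H^s$ norm. In dimension two the norm exceeds a power of $\log t$ along a sequence of times. We also treat coupled condensates, and prove generic polynomial growth for the continuous resonant equation.

## 1. Introduction

Let $d\in\{2,3\}$ and $\mathsf H=\frac12(-\Delta+|x|^2)$ on $\mathbb R^d$. Let $\mathcal H^s$ be the space with norm
$$\|f\|_{\mathcal H^s}=\|\mathsf H^{s/2}f\|_2\asymp\|f\|_{H^s}+\||x|^sf\|_2 .$$
The Gross–Pitaevskii equation
$$i\partial_tu=\mathsf Hu+|u|^2u \tag{GP}$$
is globally well posed in $\mathcal H^s$ for $s\ge1$, and its energy controls the $\mathcal H^1$ norm (see [3, 18]). Can a higher norm be unbounded? This is the trapped version of Bourgain's problem [2]. It is posed explicitly by Planchon, Tzvetkov and Visciglia [18, §1]; see also Chabert [4, §1.1].

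### Previous results

For (GP) itself, polynomial upper bounds are known. In dimension two one has $\|u(t)\|_{\mathcal H^s}\lesssim\langle t\rangle^{2(s-1)/3+}$ for even $s$ [18]; see also [20].

Unbounded orbits have been constructed for modified equations.

- Faou and Raphaël [8] treated the linear oscillator with a decaying time-dependent potential. Chabert [4] treated (GP) with such a potential.
- Schwinte and Thomann [19] found growing travelling waves for two lowest Landau level (LLL) equations coupled with opposite signs. Thomann [21] built multi-solitons from them. This system is a resonant approximation of coupled trapped equations, and such waves do not exist when the two signs agree.

For the cubic equation on $\mathbb T^2$, large finite growth is due to Colliander, Keel, Staffilani, Takaoka and Tao [6]. Unbounded orbits were obtained by Hani [12] for the resonant system, and by Hani, Pausader, Tzvetkov and Visciglia [13] on $\mathbb R\times\mathbb T^2$. A recent preprint of Chen [5] constructs particular solutions on $\mathbb T^2$ whose norm tends to infinity, using the embedded integrable one-dimensional equation. Generic unboundedness is known for the integrable Szegő equation [9, 10].

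To my knowledge, no unbounded orbit of (GP) was known.

### New results

**Theorem 1.** *Let $d\in\{2,3\}$ and $s>1$. For every $u_0$ in a dense $G_\delta$ subset of $\mathcal H^s(\mathbb R^d)$, the solution of (GP) satisfies*
$$\limsup_{t\to+\infty}\|u(t)\|_{H^s}=\infty .$$
*If $d=2$, the set can be chosen so that*
$$\limsup_{t\to+\infty}\frac{\|u(t)\|_{H^s}}{(\log t)^\alpha}=\infty\qquad\text{for every }\alpha<\frac{s-1}{2s+1}.$$

In particular, unbounded orbits start arbitrarily close to zero, to the ground state and to every vortex state.

The method also applies to systems
$$i\partial_tu=\mathsf Hu+F(u),\qquad F_j(u)=\sum_{k=1}^p g_{jk}|u_k|^2u_j,\quad g_{jk}\in\mathbb R. \tag{1.1}$$
A *solution* on an interval $J$ is a function in $C(J;\mathcal H^1)\cap L^\infty_{\rm loc}(J;\mathcal H^s)$ satisfying Duhamel's formula.

**Theorem 2.** *Let $s>1$, and assume one of the following.*

*(a) $d\in\{2,3\}$, and $F(e)=\kappa e$ for some unit vector $e$ and some real $\kappa\ne0$.*

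*(b) $d=2$ and $F(u)=(|u_2|^2u_1,-|u_1|^2u_2)$.*

*Then the data for which (1.1) has a solution on $[0,\infty)$ bounded in $\mathcal H^s$ form a meagre subset of $\mathcal H^s$.*

This covers the focusing equation and every system with some $g_{jj}\neq0$. It also covers the trapped systems underlying the coupled LLL equations of [19, 21], for both signs.

Put $S(\theta)=e^{i\theta\Delta/2}$. The proofs use the resonant equation
$$i\partial_\tau v=\mathcal T_F(v),\qquad \mathcal T_F(v)=\int_{\mathbb R}S(-\theta)F(S(\theta)v)\,d\theta. \tag{R}$$
We write $\mathcal T$ when $F(u)=|u|^2u$. In that case, for $d=2$, (R) is the continuous resonant (CR) equation of Faou, Germain and Hani [7, 11, 14].

**Theorem 3.** *For every $v_0$ in a dense $G_\delta$ subset of $H^\infty(\mathbb R^2)=\bigcap_kH^k$, the solution of CR satisfies*
$$\limsup_{\tau\to+\infty}\tau^{-\alpha}\|v(\tau)\|_{H^s}=\infty\qquad\text{for all }s>1\text{ and }\alpha<\tfrac{s-1}3 .$$

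All these statements concern a limsup, not a limit. The generic set in Theorem 1 depends on $s$ and is not shown to contain Schwartz functions. The scalar LLL equation is not covered.

### Method

Section 3 shows that CR amplifies $H^s$ norms by arbitrarily large factors. A Gaussian slowly rotates a faint distant ring in phase space, turning its large radius into a large frequency.

Section 4 inserts any solution of (R) next to an arbitrary solution of (1.1). We give it amplitude $\lambda^{-s}$, concentrate it at scale $\lambda^{-1}$, and place it at distance $\lambda$ from the origin. Outside a small set of directions, its rays are ellipses that stay at distance comparable to $\lambda$ from the origin. There, an $\mathcal H^s$ bound makes the whole solution as small as the inserted piece. As a result, the piece follows (R) in a weak norm whatever the rest of the solution does. No stability of the background is needed.

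So no open set of data has uniformly bounded orbits, and Baire's theorem concludes. This last step follows Hani [12] and Gérard–Grellier [9]. Modulation by the pseudo-conformal symmetry, used in Section 3, is also central in [4, 8].

## 2. Preliminaries

Inner products are linear in the first argument. We fix a smooth radial cutoff $0\le\zeta\le1$, equal to $1$ on $|x|\le1$ and to $0$ on $|x|\ge2$, and use it in every dimension. Define the mutually dual norms
$$\|f\|_\pm=\|\langle x\rangle^{\pm1/4}f\|_2 .$$

Let $U(t)=e^{-it\mathsf H}$. Then $U(\pi)f=e^{-i\pi d/2}f(-\cdot)$, and for $|t|<\pi/2$ the lens formula reads
$$U(t)f(x)=(\cos t)^{-d/2}e^{-\frac i2|x|^2\tan t}\,\big(S(\tan t)f\big)(x/\cos t). \tag{2.1}$$

We use two standard estimates on $\mathbb R\times\mathbb R^2$. The first is the Strichartz estimate $\|Sf\|_{L^4}\lesssim\|f\|_2$. By (2.1) it also holds for $U$ on intervals of length $\pi$. The second is Bourgain's bilinear estimate [1]:
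$$\|Sf\,Sh\|_{L^2}\lesssim(R/R')^{1/2}\|f\|_2\|h\|_2 \tag{2.2}$$
if $\hat f$ is supported in $|\xi|\lesssim R$, $\hat h$ is supported in $|\xi|\asymp R'$, and $R\le R'$. Since
$$|S(\theta)f(y)|=|\theta|^{-1}\,|S(-1/\theta)\hat f(y/\theta)|,$$
a change of variables shows that (2.2) also holds when the support conditions are imposed on $f$ and $h$ themselves.

**Lemma 2.1.** *Let $d\in\{2,3\}$. The operator $\mathcal T_F:H^1\to L^2$ is well defined by duality. If $\|f\|_{H^1},\|g\|_{H^1}\le A$, then*
$$\|\mathcal T_F(f)-\mathcal T_F(g)\|_2\lesssim A^2\|f-g\|_2,\qquad \|\mathcal T_F(f)-\mathcal T_F(g)\|_-\lesssim A^2\|f-g\|_- .$$

*Proof.* We have $|F(a)-F(b)|\lesssim|a-b|(|a|^2+|b|^2)$. So it suffices to bound
$$\mathcal J(f,h)=\iint|Sf|\,|Sh|\,|Sg|^2\,dx\,d\theta$$
by $C\|g\|_{H^1}^2\|f\|_2\|h\|_2$ and by $C\|g\|_{H^1}^2\|f\|_-\|h\|_+$.

Write $x=(y,z)$ with $y\in\mathbb R^2$, omitting $z$ if $d=2$. Let $S_y$ be the free flow in $y$. The flow in $z$ is unitary on $L^2_z$ and $H^1_z$, so
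$$\mathcal J(f,h)\lesssim\Big(\iint\|S_yf(\cdot,z)\,S_yh(\cdot,z')\|_{L^2_{\theta,y}}^2dz\,dz'\Big)^{1/2}\,\|S_yg\|^2_{L^4_{\theta,y}H^1_z}.$$
The Strichartz and Minkowski inequalities give the first bound.

Let $f_j,h_j$ be the restrictions of $f,h$ to $2^j\le\langle x\rangle<2^{j+1}$. If $k\ge j+3$, split $h_k$ according to which coordinate is largest, and include that coordinate in $y$. Then (2.2) applies. By symmetry, for all $j,k$,
$$\mathcal J(f_j,h_k)\lesssim2^{-|j-k|/2}\|f_j\|_2\|h_k\|_2\|g\|_{H^1}^2 .$$
Schur's test gives the second bound. ∎

We record some properties of CR. Let $d=2$ and $\mathcal N=2\mathcal T$. Then $\langle\mathcal N(f),h\rangle=Q(f,f,f,h)$, where by (2.1)
$$Q(f_1,f_2,f_3,f_4)=2\iint Sf_1\overline{Sf_2}Sf_3\overline{Sf_4}=2\int_{-\pi/2}^{\pi/2}\!\int Uf_1\overline{Uf_2}Uf_3\overline{Uf_4}. \tag{2.3}$$
This form is bounded on $L^2$. Put $Q(f)=Q(f,f,f,f)$ and $\Lambda=1+x\cdot\nabla$. The form is invariant under phase rotations, Euclidean motions, $S(\gamma)$, $U(t)$ and the dilations $e^{\mu\Lambda}$. Hence $\mathcal N$ commutes with these groups, and for Schwartz $f$,
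$$\operatorname{Im}\langle\mathcal N(f),\mathsf Af\rangle=0\qquad\text{for }\mathsf A=1,\ \mathsf H,\ \Delta,\ i\Lambda. \tag{2.4}$$

Thus CR has a smooth global flow on $L^2$. A smooth flow commuting with a unitary group preserves the smooth vectors of that group, so CR preserves $H^\infty$ and the Schwartz class. It conserves $Q$ and the $L^2$, $H^1$ and $\mathcal H^1$ norms. The Leibniz rule, interpolation and Gronwall's inequality give, for integers $k$,
$$\|v(\tau)\|_{H^k}\le \exp\big(C_k\|v(0)\|_2^2\,|\tau|\big)\,\|v(0)\|_{H^k}. \tag{2.5}$$

## 3. Amplification in the continuous resonant equation

**Proposition 3.1.** *For large integers $N$ there are Schwartz solutions $v_N$ of CR and times $T_N\asymp N^{3/2}$ such that, for every $k\ge0$,*
$$\|v_N(0)\|_{H^k}\le C_k,\qquad\|\langle x\rangle^kv_N(0)\|_2\le C_kN^{k/2},\qquad\|v_N(0)\|_{\mathcal H^1}\le C .$$
*Moreover, for each $s>1$ and all sufficiently large $N$,*
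$$\|v_N(T_N)\|_{H^s}\ge c_s\frac{N^{(s-1)/2}}{\log N}.$$

We work with radial solutions of $i\dot v=\mathcal N(v)$. This changes time by a factor of $2$.

### 3.1. The radial equation

Let $L_n$ be the Laguerre polynomials. The functions $\psi_n=\pi^{-1/2}L_n(|x|^2)e^{-|x|^2/2}$ form an orthonormal basis of radial $L^2$, and $\mathsf H\psi_n=(2n+1)\psi_n$. In this section $f_n=\langle f,\psi_n\rangle$.

Set $K_+\psi_n=(n+1)\psi_{n+1}$ and $K_-\psi_n=n\psi_{n-1}$. The Laguerre recurrences give
$$-\Delta=\mathsf H+K_++K_-,\quad\Lambda=K_+-K_-,\quad[K_-,K_+]=\mathsf H,\quad[\mathsf H,K_\pm]=\pm2K_\pm. \tag{3.1}$$
Let $\omega_n=4^{-n}\binom{2n}n$. Then
$$\omega_n-\omega_{n+1}=\frac{\omega_n}{2n+2},\qquad\omega_n^{-2}=\pi n+O(1). \tag{3.2}$$
In particular, $\omega_n$ is decreasing and convex.

By (2.3), $Q(\psi_j,\psi_i,\psi_l,\psi_k)$ vanishes unless $j+l=i+k$. In that case it equals $2\int_0^\infty L_jL_iL_lL_ke^{-2r}dr$. We need the identity
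$$2\int_0^\infty L_jL_lL_{j+l}\,e^{-2r}dr=\omega_j\omega_l. \tag{3.3}$$
To prove it, use $\sum L_n(r)x^n=(1-x)^{-1}e^{-rx/(1-x)}$ to obtain
$$\sum_{j,l,k}x^jy^lz^k\cdot2\int_0^\infty L_jL_lL_ke^{-2r}dr=\frac2{2-x-y-z+xyz}.$$
Replace $(x,y)$ by $(x/z,y/z)$ and take the constant term in $z$. For small $x,y$ it equals
$$\frac1{2\pi i}\oint_{|z|=1/2}\frac{2\,dz}{2z-z^2-(x+y-xy)}=\frac1{\sqrt{(1-x)(1-y)}}=\sum_{j,l}\omega_j\omega_lx^jy^l ,$$
which is (3.3).

Now let $q=a\psi_0+w$ with $w_0=w_1=0$. Define
$$m=\sum|w_n|^2,\quad X=\sum\omega_n|w_n|^2,\quad E=\sum n|w_n|^2,\quad B=\sum(n+1)\bar w_nw_{n+1},$$
$$P_k=\sum_{j+l=k}\omega_j\omega_lw_jw_l,\qquad R_k=\omega_k\sum_j\omega_j\bar w_jw_{j+k},\qquad\Gamma=\sum_kP_k\bar w_k .$$
Expanding and using (3.3) gives
$$\mathcal N(q)_k=|a|^2a\,\delta_{k0}+2|a|^2\omega_kw_k+f_k,\qquad f_k:=\bar aP_k+2aR_k+\mathcal N(w)_k, \tag{3.4}$$
$$Q(q)=|a|^4+4|a|^2X+4\operatorname{Re}(\bar a\Gamma)+Q(w). \tag{3.5}$$
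Note that $f_0=2aX+\Gamma$ and $f_1=2aR_1+\mathcal N(w)_1$.

Let $P^*,R^*$ be defined like $P,R$, with $p_n=|w_n|$ in place of $w_n$.

**Lemma 3.2.** *For every $N\ge2$,*
$$\|P^*\|_{\ell^2}\lesssim X,\qquad\|R^*\|_{\ell^2}\lesssim X\sqrt{\log N}+mN^{-1/2}.$$

*Proof.* We have $P_0^*=0$ and $R^*_0=X$. Fix a dyadic block $\ell\le k<2\ell$, and let $X_\ell=\sum_{\ell/2\le n<4\ell}\omega_np_n^2$. Consider $P^*_k$, where by symmetry we may take $j\le k/2$, and the part of $R_k^*$ with $j\le k$. By Young's inequality, their $\ell^2$ norms on the block are at most
$$C\ell^{-1/2}\Big(\sum_{j\le2\ell}\omega_jp_j\Big)\Big(\sum_{\ell/2\le n<4\ell}p_n^2\Big)^{1/2}\lesssim\ell^{-1/2}\cdot\ell^{1/4}X^{1/2}\cdot\ell^{1/4}X_\ell^{1/2}.$$
The squares sum over the blocks to $O(X^2)$.

For $j>k$ we have $\omega_j\lesssim\omega_{j+k}$. So the rest of $R_k^*$ is at most
$$C\omega_k\sum_{j>k}\omega_jp_j^2\le C\omega_k\min(X,\omega_km).$$
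Use the first bound for $k\le N$ and the second for $k>N$. ∎

### 3.2. Initial data and modulation

Set
$$\eta=\frac{N^{-1/2}}{\log N},\qquad X_*=\eta^2\omega_N,\qquad T=\frac{\pi N}{\omega_N}.$$
As $N\to\infty$,
$$\eta^3=o(X_*),\qquad X_*T=\pi\eta^2N=\pi(\log N)^{-2}. \tag{3.6}$$

Let $h$ be the $L^2$-normalisation of $\zeta(|x|-2\sqrt N)$. Then $\|h\|_{H^k}\le C_k$ and $\|(\mathsf H-2N)h\|_2\lesssim\sqrt N$. Hence $\sum(n-N)^2|h_n|^2\lesssim N$. In particular, the modes with $|n-N|>N^{7/8}$ carry mass $O(N^{-3/4})=o(\omega_N)$.

Let $w(0)$ be $h-h_0\psi_0-h_1\psi_1$, rescaled to have $L^2$ norm $\eta$. Take $v(0)=\psi_0+w(0)$. The initial bounds of Proposition 3.1 hold, and
$$m(0)=\eta^2,\quad X(0)=(1+o(1))X_*,\quad E(0)=(1+o(1))\eta^2N,\quad\|\nabla w(0)\|_2\lesssim\eta. \tag{3.7}$$

Put $q(t)=e^{\mu(t)\Lambda}S(\gamma(t))v(t)$, where $\mu,\gamma$ are real and vanish at $t=0$. By (3.1),
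$$i\dot q=\mathcal N(q)-\mathsf Lq,\qquad\mathsf L=\beta K_++\bar\beta K_-+(\operatorname{Re}\beta)\mathsf H,\qquad\beta=-\tfrac12e^{-2\mu}\dot\gamma-i\dot\mu .$$
We determine $\beta$ by
$$\beta q_0+2\bar\beta q_2=\mathcal N(q)_1. \tag{3.8}$$
While $|q_0|>2|q_2|$, this is a smooth ODE for $(\mu,\gamma)$. It gives $i\dot q_1=-3(\operatorname{Re}\beta)q_1$, so $q_1\equiv0$. Thus $q=a\psi_0+w$ as in §3.1, with $|a|^2+m=1+\eta^2$, and
$$i\dot a=(|a|^2+2X-\operatorname{Re}\beta)a+\Gamma,\qquad i\dot w_k=2|a|^2\omega_kw_k+f_k-(\mathsf Lw)_k\quad(k\ge2). \tag{3.9}$$

We have $E=\frac12\langle(\mathsf H-1)q,q\rangle$ and $B=\langle K_-q,q\rangle$. By (2.4) and (3.1), the term $\mathcal N(q)$ does not contribute to their derivatives. The commutation relations give
$$\dot E=i(\beta\bar B-\bar\beta B),\qquad\dot B=i\beta(1+\eta^2+2E)+2i(\operatorname{Re}\beta)B. \tag{3.10}$$

### 3.3. An almost conserved quantity

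Consider the maximal subinterval of $[0,T]$, starting at $0$, on which the modulation is defined and
$$m\le2\eta^2,\qquad X\le2X_*,\qquad E\le2\eta^2N. \tag{3.11}$$
On this interval, Lemma 3.2, (3.6) and (3.8) give
$$|\Gamma|\lesssim\eta X_*,\quad\|f\|_{\ell^2}\lesssim X_*\sqrt{\log N},\quad|B|\lesssim\eta^2N,\quad\beta=2R_1+o(X_*)=O(X_*). \tag{3.12}$$

For $j,l\ge2$ let $D_{jl}=1-2\omega_j-2\omega_l+2\omega_{j+l}$. By convexity and (3.2), $0\le D_{j+1,l}-D_{jl}\le1/j$. Therefore
$$D_{jl}\ge D_{22}=\tfrac3{64}.$$
Set $\chi_{jl}=\omega_j\omega_l/D_{jl}$ for $j,l\ge2$, and $\chi_{jl}=0$ otherwise. Then $\chi$ is symmetric, and for $j,l\ge2$,
$$\chi_{jl}\lesssim\omega_j\omega_l,\qquad|\chi_{j\pm1,l}-\chi_{jl}|\lesssim\omega_j\omega_l/j. \tag{3.13}$$
Define
$$Z=\bar a\sum_{j,l}\chi_{jl}w_jw_l\bar w_{j+l}=O(\eta X_*).$$

We differentiate $Z$ using (3.9). There are four contributions.

1. The terms $|a|^2a$ and $2|a|^2\omega_kw_k$ multiply each monomial by $i|a|^2D_{jl}$. They contribute $i|a|^2\bar a\Gamma$.

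2. The rest of $\dot a$ is $O(X_*)$. It contributes $O(\eta X_*^2)$.

3. The terms $f_k$ contribute at most $C\|f\|_{\ell^2}(\|P^*\|_{\ell^2}+\|R^*\|_{\ell^2})\lesssim X_*^2\log N$.

4. After shifting indices, the terms $\mathsf Lw$ contribute
$$i(\operatorname{Re}\beta)Z+i\bar a\beta\sum\chi^+_{jl}w_jw_l\bar w_{j+l+1}+i\bar a\bar\beta\sum\chi^-_{jl}w_jw_l\bar w_{j+l-1},$$
where
$$\chi^+_{jl}=(j+1)\chi_{j+1,l}+(l+1)\chi_{j,l+1}-(j+l+1)\chi_{jl},$$
$$\chi^-_{jl}=j\chi_{j-1,l}+l\chi_{j,l-1}-(j+l)\chi_{jl}.$$
By (3.13), $|\chi_{jl}^\pm|\lesssim\omega_j\omega_l$. So this contribution is at most $C|\beta|\,\eta\,\|P^*\|_{\ell^2}\lesssim\eta X_*^2$.

By (3.9), $\frac d{dt}|a|^4=4|a|^2\operatorname{Im}(\bar a\Gamma)$. This cancels against the first contribution, and so
$$\Big|\frac d{dt}\big(|a|^4+4\operatorname{Re}Z\big)\Big|\lesssim X_*^2\log N .$$
By (3.6), $|a|^4$ varies by $o(X_*)$, and hence so does $m$. The quantity (3.5) is conserved and $Q(w)\lesssim\eta^4=o(X_*)$, so $X$ also varies by $o(X_*)$. By (3.10), $E$ varies by $O(X_*T\eta^2N)$. Therefore, uniformly in time,
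$$m=(1+o(1))\eta^2,\qquad X=(1+o(1))X_*,\qquad E=(1+o(1))\eta^2N. \tag{3.14}$$

These bounds improve (3.11). Also $|\mu|+|\gamma|\lesssim X_*T=o(1)$, and $|q_2|\ll|q_0|$. So the modulation exists, and (3.14) holds, on all of $[0,T]$.

### 3.4. The ring rotates

The three relations (3.14) force $w$ to stay concentrated near $n=N$. Let $z_n=\omega_N/\omega_n$. By (3.2),
$$z_n^2=\frac{n+1}N+O\Big(\frac{1+n/N}N\Big).$$
So the sums $\sum p_n^2$, $\sum z_n^{-1}p_n^2$ and $\sum z_n^2p_n^2$ all equal $(1+o(1))\eta^2$. Put
$$\Upsilon(z)=z^2+\frac2z-3=\frac{(z-1)^2(z+2)}z\ge0 .$$
Then $\sum\Upsilon(z_n)p_n^2=o(\eta^2)$.

We have $|z^{-1}-z^2|^2\lesssim\Upsilon(z)(z^2+z^{-1})$ and $z_{n+1}\asymp z_n$. By Cauchy–Schwarz,
$$\sum|z_n^{-1}-z_n^2|\,p_np_{n+1}=o(\eta^2).$$
Since $\omega_1=\frac12$, it follows that
$$2R_1-\frac{\omega_N}NB=\omega_N\sum\Big(z_n^{-1}-\frac{n+1}N\Big)\bar w_nw_{n+1}=o(X_*).$$
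Now (3.10) and (3.12) give $\dot B=i\frac{\omega_N}NB+o(X_*)$. Hence
$$B(T)=-B(0)+o(\eta^2N).$$

By (3.1), $\|\nabla w\|_2^2=m+2E+2\operatorname{Re}B$. At $t=0$, (3.7) gives $\operatorname{Re}B(0)=-(1+o(1))\eta^2N$. Therefore $\|\nabla w(T)\|_2^2=(4+o(1))\eta^2N$. By interpolation,
$$\|w(T)\|_{\dot H^s}\ge\|\nabla w(T)\|_2^s\,\|w(T)\|_2^{1-s}\gtrsim\eta N^{s/2}=\frac{N^{(s-1)/2}}{\log N}.$$
Finally $\|v(T)\|_{\dot H^s}=e^{-s\mu(T)}\|q(T)\|_{\dot H^s}$ with $\mu(T)=o(1)$, and $\|a\psi_0\|_{\dot H^s}=O(1)$. This proves Proposition 3.1. ∎

## 4. Inserting a resonant solution next to an arbitrary solution

Fix $d\in\{2,3\}$, $s>1$ and $F$. For $\lambda\ge4$ put
$$G_\lambda f(x)=\lambda^{d/2}f\big(\lambda(x-\lambda e_1)\big),\qquad\varepsilon=\lambda^{d-2-2s}\le\lambda^{-1},$$
$$\mathcal Z_\lambda f(y)=\zeta(y/\lambda)\,\lambda^s(G_\lambda^{-1}f)(y).$$
In the original variables the cutoff is $\zeta(x-\lambda e_1)$, and $|x|\ge\lambda/2$ on its support. Scaling gives, uniformly in $\lambda$,
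$$\|\mathcal Z_\lambda f\|_{H^s}\lesssim\|f\|_{\mathcal H^s},\qquad\|\lambda^{-s}G_\lambda f\|_{\mathcal H^s}\lesssim\|f\|_{H^s}+\lambda^{-2s}\||y|^sf\|_2. \tag{4.1}$$

**Proposition 4.1.** *There are $b,C,\lambda_0>0$, depending only on $d,s,F$, with the following property. Let $\lambda\ge\lambda_0$, $1\le A\le\log\lambda$ and $0<\tau\le\log\lambda$. Assume that:*

- *$v\in C([0,\tau];H^1)$ solves (R), with $\sup\|v\|_{H^1}\le A$;*
- *$u$ solves (1.1) on $[0,\pi\tau/\varepsilon]$, with $\sup\|u\|_{\mathcal H^s}\le A$;*
- *$u(0)=u_*+\lambda^{-s}G_\lambda v(0)$, with $u_*$ supported in $|x|\le\lambda/2$.*

*Then, with $n=\lfloor\tau/\varepsilon\rfloor$,*
$$\|\mathcal Z_\lambda U(-n\pi)u(n\pi)-v(\tau)\|_-\le e^{CA^2\tau}\lambda^{-b}.$$

### 4.1. Test functions

For $K\ge2$, write $a\lessapprox a'$ if $a\le CK^Ca'$ with $C$ independent of $K$, $\lambda$ and the functions involved. Given $h$ with $\|h\|_+\le1$, set $h^K=\zeta(\cdot/K)h$ and define $\varphi$ by
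$$\hat\varphi(\xi)=\zeta(\xi/K)\big(1-\zeta(K\xi_2)\big)\,\widehat{h^K}(\xi). \tag{4.2}$$
Then $\hat\varphi$ is supported in $\{|\xi|\le2K,\ |\xi_2|\ge1/K\}$. Each fixed Schwartz seminorm of $\varphi$ is $\lessapprox1$. Moreover, uniformly in $K$,
$$\|\varphi\|_+\lesssim1,\qquad|\langle r,h-\varphi\rangle|\lesssim K^{-1/4}\|r\|_{H^1}. \tag{4.3}$$

For the first bound, note that $\|h\|_+=\|\hat h\|_{H^{1/4}}$. Indicators of half-spaces are bounded multipliers on $H^{1/4}$ [17]. The function $\zeta(K\xi_2)$ is an integral of such indicators against a measure of total variation $\|\zeta'\|_{L^1}$. The multiplier $\zeta(\xi/K)$ is bounded in $W^{1,\infty}$.

For the second bound, the spatial cutoff costs $K^{-1/4}\|r\|_2$, and the high-frequency cutoff costs $K^{-1}\|r\|_{H^1}$. The strip $|\xi_2|\le2/K$ costs $CK^{-1/4}\|r\|_2$, by Hölder's inequality and the embedding $H^{1/4}(\mathbb R)\subset L^4(\mathbb R)$ in the variable $\xi_2$.

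### 4.2. One half-period of the trap

**Lemma 4.2.** *Let $\lambda\ge8K^2$ and let $\varphi$ be as in (4.2). Let $u$ solve (1.1) on an interval $J\subset[-\pi/2,\pi/2]$, with $\sup_J\|u\|_{\mathcal H^s}\le K$. Put*
$$I_J=\varepsilon^{-1}\lambda^s\int_J\langle F(u(t)),U(t)G_\lambda\varphi\rangle\,dt .$$
*Then $|I_J|\lessapprox1$. If $J=[-\pi/2,\pi/2]$, then*
$$|I_J-\langle\mathcal T_F(\mathcal Z_\lambda u(0)),\varphi\rangle|\lessapprox\lambda^{-1/20}.$$

*Proof.* **Step 1: the test function avoids the centre.** By (2.1),
$$|U(t)G_\lambda\varphi(x)|=c_d\Big(\frac\lambda{\cos t}\Big)^{d/2}\Big|\int e^{i\lambda^2\Psi(\xi)/\cos t}\,\hat\varphi(\xi)\,d\xi\Big|,$$
where
$$\Psi(\xi)=(x/\lambda-e_1\cos t)\cdot\xi-\tfrac12|\xi|^2\sin t .$$
Thus $\nabla\Psi=x/\lambda-\mathbf p$, with $\mathbf p=e_1\cos t+\xi\sin t$.

On the support of $\hat\varphi$ we have $|\sin t|\le K|\mathbf p|$ and $|\cos t|\le(1+2K^2)|\mathbf p|$. Hence $|\mathbf p|\ge1/(4K^2)$. Put $\ell=\lambda/(8K^2)$. For $|x|\le\ell$ we get $|\nabla\Psi|\ge1/(8K^2)$. Repeated integration by parts gives
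$$|U(t)G_\lambda\varphi(x)|\lessapprox\lambda^{-3s-1}\qquad(|x|\le\ell,\ |t|<\pi/2).$$

Let $u^\sharp=(1-\zeta(2x/\ell))u$. Since $\varepsilon^{-1}\lambda^s\le\lambda^{3s}$ and $\|u\|_3\lesssim K$, replacing $u$ by $u^\sharp$ changes $I_J$ by $\lessapprox\lambda^{-1}$.

**Step 2: rescaling.** Define
$$W^\sharp(\theta)=\lambda^sG_\lambda^{-1}u^\sharp(\theta/\lambda^2),\qquad\Phi(\theta)=G_\lambda^{-1}U(\theta/\lambda^2)G_\lambda\varphi .$$
By the choice of $\varepsilon$, the modified integral is exactly
$$\int_{\lambda^2J}\langle F(W^\sharp),\Phi\rangle\,d\theta. \tag{4.4}$$
Since $\nabla$ maps $\mathcal H^s$ to $\mathcal H^{s-1}$,
$$\|u\|_{L^2(|x|\ge\ell/2)}\lessapprox\lambda^{-s},\qquad\|\nabla u\|_{L^2(|x|\ge\ell/2)}\lessapprox\lambda^{1-s}. \tag{4.5}$$
Therefore $\|W^\sharp(\theta)\|_{H^1}\lessapprox1$.

The free dispersive estimate, (2.1), and the inequality $\cos t+\lambda^2|\sin t|\gtrsim\langle\lambda^2t\rangle$ give
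$$\|\Phi(\theta)\|_\infty\lessapprox\langle\theta\rangle^{-d/2},\qquad\|\Phi(\theta)\|_2\lesssim1. \tag{4.6}$$

**Step 3: large $\theta$.** We claim that (4.4) is $\lessapprox1$, and that for $\Theta\ge1$ the region $|\theta|\ge\Theta$ contributes $\lessapprox\Theta^{-1/4}$.

If $d=3$, this follows from $\|W^\sharp\|_3\lessapprox1$ and (4.6).

If $d=2$, then $\|u\|_\infty\lesssim K$ because $s>1$. With $\chi=1-\zeta(2x/\ell)$,
$$(i\partial_t-\mathsf H)u^\sharp=\chi F(u)+\tfrac12[\Delta,\chi]u .$$
By (4.5), the right side has $L^2$ norm $\lessapprox\lambda^{-s}$. The Strichartz estimate for $U$ gives
$$\|W^\sharp\|_{L^4(\lambda^2J\times\mathbb R^2)}=\lambda^s\|u^\sharp\|_{L^4(J\times\mathbb R^2)}\lessapprox1 .$$
By (4.6), $\|\Phi(\theta)\|_4^4\lessapprox\langle\theta\rangle^{-2}$. Hölder's inequality proves the claim, and with it the first assertion of the lemma.

Now let $J=[-\pi/2,\pi/2]$ and $w=\mathcal Z_\lambda u(0)$. Since $\|w\|_{H^1}\lesssim K$, the same tail bound holds for
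$$\langle\mathcal T_F(w),\varphi\rangle=\int_{\mathbb R}\langle F(S(\theta)w),S(\theta)\varphi\rangle\,d\theta .$$

**Step 4: the region $|\theta|\le\Theta:=\lambda^{1/5}$.** We have
$$\lambda^{-2}G_\lambda^{-1}\mathsf HG_\lambda=-\tfrac12\Delta+\tfrac12+V,\qquad V(y)=\frac{y_1}{\lambda^2}+\frac{|y|^2}{2\lambda^4}.$$
Let $S^\circ(\theta)=e^{-i\theta/2}S(\theta)$. For $k=1,2$ we have $\||y|^kS(\theta)\varphi\|_2\lessapprox\Theta^k$. With Duhamel's formula this gives
$$\|\Phi-S^\circ\varphi\|_2\lessapprox\Theta^3\lambda^{-2},\qquad\|S^\circ\varphi\|_{L^2(|y|\ge\lambda)}\lessapprox\Theta\lambda^{-1}. \tag{4.7}$$

Let $W^\flat=\zeta(y/\lambda)W^\sharp$. Near the support of this cutoff, $u^\sharp=u$. So $W^\flat(0)=w$, and
$$\big(i\partial_\theta+\tfrac12\Delta-\tfrac12\big)W^\flat=VW^\flat+\tfrac12[\Delta,\zeta(\cdot/\lambda)]W^\sharp+\varepsilon\,\zeta(\cdot/\lambda)F(W^\sharp).$$
Each term on the right has $L^2$ norm $\lessapprox\lambda^{-1}$; for the last one use $H^1\subset L^6$. Hence
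$$\|W^\flat-S^\circ w\|_2\lessapprox\Theta\lambda^{-1}.$$
Using $H^1\subset L^4$, we deduce $\|F(W^\flat)-F(S^\circ w)\|_1\lessapprox\Theta\lambda^{-1}$.

In $\langle F(W^\sharp),\Phi\rangle$, use (4.7) to replace $\Phi$ by $S^\circ\varphi$, and then $W^\sharp$ by $W^\flat$. Finally replace $W^\flat$ by $S^\circ w$, using $\|S^\circ\varphi\|_\infty\lessapprox1$. Each replacement costs $\lessapprox\Theta\lambda^{-1}$, and the phases $e^{-i\theta/2}$ cancel. The total error is
$$\lessapprox\lambda^{-1}+\Theta^2\lambda^{-1}+\Theta^{-1/4}\lesssim\lambda^{-1/20}.\qquad∎$$

### 4.3. Proof of Proposition 4.1

Take $K=\lambda^c$, with $c>0$ small and fixed below. For large $\lambda$ we have $A,\tau\le K$ and $\lambda\ge8K^2$. Put
$$w_k=\mathcal Z_\lambda U(-k\pi)u(k\pi),\qquad r_k=w_k-v(k\varepsilon),\qquad0\le k\le n .$$
Then $\|w_k\|_{H^1}\lesssim A$. Also $w_0=\zeta(\cdot/\lambda)v(0)$, so $\|r_0\|_-\le A\lambda^{-1/4}$.

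Let $\|h\|_+\le1$ and let $\varphi$ be given by (4.2). Duhamel's formula gives
$$\frac d{dt}\lambda^s\langle u,U(t)G_\lambda\varphi\rangle=-i\lambda^s\langle F(u),U(t)G_\lambda\varphi\rangle .$$
At $t=k\pi$, the differentiated quantity differs from $\langle w_k,\varphi\rangle$ by at most $C\lambda^sA\|\varphi\|_{L^2(|y|\ge\lambda)}\lessapprox\lambda^{-1}$.

The operator $U(\pi)$ commutes with $F$. So $t\mapsto U(-j\pi)u(t+j\pi)$ solves (1.1). For $k\geq1$, split $[0,k\pi]$ into the intervals $|t-j\pi|\le\pi/2$ with $1\le j<k$, and two end intervals. Lemma 4.2 yields
$$\Big|\Big\langle w_k-w_0+i\varepsilon\sum_{j=0}^{k-1}\mathcal T_F(w_j),\varphi\Big\rangle\Big|\lessapprox\lambda^{-1}+\varepsilon+k\varepsilon\lambda^{-1/20}\lessapprox\lambda^{-1/20}.$$
By Lemma 2.1,
$$\Big\|v(k\varepsilon)-v(0)+i\varepsilon\sum_{j=0}^{k-1}\mathcal T_F(v(j\varepsilon))\Big\|_2\lesssim A^5\tau\varepsilon .$$

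Subtract these two estimates, apply (4.3) and the weighted bound of Lemma 2.1, and take the supremum over $h$. We obtain
$$\|r_k\|_-\le CA^2\varepsilon\sum_{j<k}\|r_j\|_-+C\big(A\lambda^{-1/4}+AK^{-1/4}+K^C\lambda^{-1/20}\big).$$
The coefficient of the sum does not depend on $K$.

Choose $c$ so small that $K^C\le\lambda^{1/40}$. Since $A\le\log\lambda$, the last term is then at most $\lambda^{-2b}$ for some $b\in(0,\frac14)$ and all large $\lambda$. The discrete Gronwall inequality and the bound $\|v(\tau)-v(n\varepsilon)\|_2\lesssim A^3\varepsilon$ finish the proof. ∎

## 5. Proofs of the theorems

For a continuous nondecreasing function $\rho\ge1$, let $\mathcal B(\rho)$ be the set of data for which (1.1) has a solution on $[0,\infty)$ with $\|u(t)\|_{\mathcal H^s}\le\rho(t)$.

This set is closed in $\mathcal H^s$. Indeed, such solutions have time derivatives locally bounded in $\mathcal H^{-1}$, and $\mathcal H^s$ embeds compactly in $\mathcal H^1$. So any sequence of them has a subsequence converging in $C_{\rm loc}([0,\infty);\mathcal H^1)$. The limit is a solution obeying the same bound.

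If $\mathcal B(\rho)$ has nonempty interior, it contains a ball of some radius $r>0$ centred at some $u_*\in C_c^\infty$. We rule this out.

### 5.1. Proof of Theorem 2

Say that (R) *amplifies* if for every $M$ it has a solution $v\in C([0,\tau];H^1)$, for some $\tau>0$, with Schwartz initial value and $\|v(\tau)\|_{H^s}>M\|v(0)\|_{H^s}$.

**Lemma 5.1.** *If (R) amplifies, then $\mathcal B(\rho)$ is nowhere dense for every constant $\rho$.*

*Proof.* Suppose $\mathcal B(\rho)$ contains a ball as above. Take $v$ with amplification factor $M$. The symmetry $v\mapsto\delta v(\delta^2\cdot)$ lets us assume $\|v(0)\|_{H^s}=c_0r$, where $c_0$ is a small fixed constant.

By (4.1), $u_*+\lambda^{-s}G_\lambda v(0)$ lies in the ball for all large $\lambda$. Apply Proposition 4.1 with $A$ and $\tau$ fixed. As $\lambda\to\infty$, we obtain functions of $H^s$ norm at most $C\rho$ that converge to $v(\tau)$ in $\|\cdot\|_-$. Here $C$ is the constant in (4.1), which does not depend on $v$. Lower semicontinuity gives $Mc_0r\le C\rho$. This is false for large $M$. ∎

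It remains to check amplification in each case.

**The scalar equation, $d=2$.** This is Proposition 3.1.

**The scalar equation, $d=3$.** Write $x=(y,z)$ and $\mathcal Y=H^1(\mathbb R_z;L^2(\mathbb R^2_y))$. For $0\le\nu\le1$, define $\mathcal T^\nu$ like $\mathcal T$, with $S$ replaced by
$$S^\nu(\theta)=e^{i\theta(\Delta_y+\nu^2\partial_z^2)/2}.$$
The Strichartz and Minkowski inequalities give $\|S^\nu f\|_{L^4_{\theta,y}H^1_z}\lesssim\|f\|_{\mathcal Y}$. Since $H^1_z$ is an algebra, this estimate and its dual show that the cubic maps $\mathcal T^\nu$ are bounded on $\mathcal Y$, uniformly in $\nu$.

By dominated convergence, $S^\nu f\to S^0f$ in $L^4_{\theta,y}H^1_z$ as $\nu\to0$. Likewise $e^{-i\theta\nu^2\partial_z^2/2}$ tends strongly to the identity on $L^{4/3}_{\theta,y}H^1_z$. Hence $\mathcal T^\nu(f)\to\mathcal T^0(f)$ in $\mathcal Y$ for each $f$.

The operator $\mathcal T^0$ is the CR operator acting for each fixed $z$. So
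$$V^0(\tau,y,z)=\zeta(z)\,v_N(\zeta(z)^2\tau,y)$$
solves $i\dot V=\mathcal T^0(V)$. By Gronwall's inequality, for small $\nu$ the solution $V^\nu$ of $i\dot V=\mathcal T^\nu(V)$ with the same initial value exists on $[0,T_N]$. It converges to $V^0$ in $C([0,T_N];\mathcal Y)$. It is continuous with values in $H^\infty$, because the flow is smooth and commutes with translations.

The function $v(\tau,y,z)=V^\nu(\tau,y,\nu z)$ solves (R) on $\mathbb R^3$. We have $\nu^{1/2}\|v(0)\|_{H^s}\le C$, uniformly in $N$ and $\nu$. On the other hand,
$$\liminf_{\nu\to0}\nu^{1/2}\|v(T_N)\|_{H^s}\ge\|\langle D_y\rangle^sV^0(T_N)\|_2\ge\|v_N(T_N)\|_{H^s}.$$
The right side tends to infinity with $N$.

**Case (a).** We have $\mathcal T_F(ve)=\kappa\mathcal T(v)e$ and $\overline{\mathcal T(v)}=\mathcal T(\bar v)$. Rescaling time, and conjugating if $\kappa<0$, reduces this case to the scalar one.

**Case (b).** Identify $\mathbb R^2$ with $\mathbb C$. Let $\Pi$ be the orthogonal projector onto the Bargmann–Fock space of $L^2$ functions $f(z)e^{-|z|^2/2}$ with $f$ entire. On that space, $\mathcal T_F$ is a positive multiple of $\Pi F$ [11, Lemma 8.2]. So (R) restricts to the coupled LLL system.

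By [19, Theorem 1.6], that system has nonzero solutions whose components have the form
$$e^{-ic_j\tau}\,U_j(z+\varsigma\tau)\,e^{\frac\tau2(\bar z\varsigma-z\bar\varsigma)},$$
with $c_j\in\mathbb R$, $\varsigma\in\mathbb C\setminus\{0\}$ and $U_j$ Schwartz. Their $H^s$ norms grow like $\tau^s$.

In every case, the data with bounded orbits form the union of the nowhere dense sets $\mathcal B(\rho)$, $\rho=1,2,\dots$. This proves Theorem 2. ∎

### 5.2. The logarithmic rate

**Lemma 5.2.** *For (GP) with $d=2$, let $0<\alpha<\frac{s-1}{2s+1}$, $M\ge1$ and $\rho(t)=M\log^\alpha(e+t)$. Then $\mathcal B(\rho)$ is nowhere dense.*

*Proof.* Suppose $\mathcal B(\rho)$ contains a ball centred at $u_*\in C_c^\infty$. Put
$$v=\delta v_N(\delta^2\cdot),\qquad\tau=\delta^{-2}T_N,\qquad\log\lambda=N^{s+1/2}.$$
By (4.1) and Proposition 3.1, we can fix $\delta>0$ so that $u_*+\lambda^{-s}G_\lambda v(0)$ lies in the ball for all large $N$. Constants below are independent of $N$.

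The $H^1$ norm of $v$ is conserved, and $\log(e+\pi\tau/\varepsilon)\lesssim\log\lambda$. So Proposition 4.1 applies with
$$A=CN^{\alpha(s+1/2)},\qquad\text{where }\alpha(s+\tfrac12)<\tfrac{s-1}2 .$$
In particular $A^2\tau=o(\log\lambda)$. We obtain a function $w$ with
$$\|w\|_{H^s}\lesssim A,\qquad\|w-v(\tau)\|_-\le\lambda^{-b/2}.$$

Let $g=\zeta(\cdot/\lambda^b)w$. The conserved $\mathcal H^1$ norm gives $\||y|v(\tau)\|_2\lesssim1$. Hence $\|g\|_{H^s}\lesssim A$ and $\|g-v(\tau)\|_2\lesssim\lambda^{-b/4}$. By (2.5),
$$\|v(\tau)\|_{H^{s+1}}\le e^{CN^{3/2}}=\lambda^{o(1)}.$$
Splitting at frequency $\Xi=\lambda^{b/(8s)}$ gives
$$\|v(\tau)\|_{H^s}\lesssim A+\Xi^s\lambda^{-b/4}+\Xi^{-1}\lambda^{o(1)}\lesssim N^{\alpha(s+1/2)} .$$
This contradicts $\|v(\tau)\|_{H^s}\gtrsim N^{(s-1)/2}/\log N$. ∎

### 5.3. Proof of Theorem 1

The next lemma converts growth in $\mathcal H^s$ into growth of derivatives.

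**Lemma 5.3.** *For every $\mathcal H^s$ solution of (GP) there are $\delta,C>0$ such that, for all $t$,*
$$\|u(t)\|_{\mathcal H^s}\le C\big(\|u(t)\|_{H^s}+\|u(t+\delta)\|_{H^s}\big).$$

*Proof.* Let
$$\mathfrak h_f(x,\xi)=\big|\big\langle f,\ e^{i\xi\cdot(\cdot)}e^{-|\cdot-x|^2/2}\big\rangle\big|^2$$
be the Husimi density of $f$. Its marginals are Gaussian convolutions of $|f|^2$ and $|\hat f|^2$. Under $U(t)$ it is transported by the rotation
$$(x,\xi)\mapsto(x\cos t+\xi\sin t,\ \xi\cos t-x\sin t).$$
For $0<\delta\le1$ define
$$\|f\|_{(\delta)}^2=\iint(1+|\xi|^2+\delta^2|x|^2)^s\,\mathfrak h_f\asymp\|f\|_{H^s}^2+\|\langle\delta x\rangle^sf\|_2^2 .$$
The transport property gives, with constants independent of $\delta$,
$$\|U(t)f\|_{(\delta)}\lesssim\|f\|_{(\delta)}\quad(|t|\le\delta),\qquad\|f\|_{(\delta)}\lesssim\|f\|_{H^s}+\|U(\delta)f\|_{H^s}. \tag{5.1}$$
The tame product estimate gives $\||u|^2u\|_{(\delta)}\lesssim\|u\|_\infty^2\|u\|_{(\delta)}$.

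The $\mathcal H^1$ Strichartz theory [3] and energy conservation bound $u$ in $L^{8/d}([t,t+1];W^{1,4})$, uniformly in $t$. Since $8/d>2$ and $W^{1,4}\subset L^\infty$,
$$\sup_t\int_t^{t+\delta}\|u\|_\infty^2\longrightarrow0\qquad(\delta\to0).$$
Duhamel's formula and Gronwall's inequality then give
$$\|u(t+\delta)-U(\delta)u(t)\|_{(\delta)}\le o_{\delta\to0}(1)\,\|u(t)\|_{(\delta)}.$$
Insert this in the second inequality of (5.1), and fix $\delta$ small enough to absorb the error. ∎

For $d=3$, take the complement of the union of the sets $\mathcal B(M)$, $M\in\mathbb N$. For $d=2$, take the complement of the union of the sets in Lemma 5.2, over integer $M$ and rational $\alpha$. By Baire's theorem these complements are dense $G_\delta$ sets. By Lemma 5.3, their elements have the growth stated in Theorem 1. ∎

### 5.4. Proof of Theorem 3

Fix $s>1$, $0<\alpha<(s-1)/3$ and $M\geq1$. The set of data in $H^\infty$ for which
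$$\|v(\tau)\|_{H^s}\le M\langle\tau\rangle^\alpha\qquad\text{for all }\tau\ge0$$
is closed and invariant under translations. Suppose it contains a neighbourhood of some $v_*$.

The translates of the functions $v_N(0)$ form a bounded subset of $H^\infty$. Hence, for some fixed $\delta>0$, the set contains $v_*(\cdot+y_0)+\delta v_N(0)$ for all large $N$ and all $y_0\in\mathbb R^2$.

As $|y_0|\to\infty$, these data converge to $\delta v_N(0)$ in $\|\cdot\|_-$. By Lemma 2.1, conservation of the $H^1$ norm and Gronwall's inequality, the solutions converge in $\|\cdot\|_-$ at each time. Lower semicontinuity gives
$$\delta\|v_N(T_N)\|_{H^s}\le M\langle\delta^{-2}T_N\rangle^\alpha\lesssim N^{3\alpha/2}.$$
This contradicts Proposition 3.1. Baire's theorem, applied over rational $s,\alpha$ and integer $M$, completes the proof. ∎

## References

1. J. Bourgain, *Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity*, Int. Math. Res. Not. (1998). See also [15, 16].
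2. J. Bourgain, *Problems in Hamiltonian PDE's*, Geom. Funct. Anal., Special Volume (2000).
3. R. Carles, *Nonlinear Schrödinger equation with time dependent potential*, Commun. Math. Sci. 9 (2011); arXiv:0910.4893.
4. M. Chabert, *A weakly turbulent solution to the cubic nonlinear harmonic oscillator on $\mathbb R^2$ perturbed by a real smooth potential decaying to zero at infinity*, arXiv:2306.11524.
5. X. Chen, *Infinite cascades for the defocusing cubic nonlinear Schrödinger equation on the square torus*, arXiv:2611.24906.
6. J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Transfer of energy to high frequencies in the cubic defocusing nonlinear Schrödinger equation*, Invent. Math. 181 (2010).
7. E. Faou, P. Germain, Z. Hani, *The weakly nonlinear large-box limit of the 2D cubic nonlinear Schrödinger equation*, J. Amer. Math. Soc. 29 (2016).
8. E. Faou, P. Raphaël, *On weakly turbulent solutions to the perturbed linear harmonic oscillator*, arXiv:2006.08206.
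9. P. Gérard, S. Grellier, *The cubic Szegő equation and Hankel operators*, Astérisque 389 (2017).
10. P. Gérard, A. Pushnitski, *An inverse problem for Hankel operators and turbulent solutions of the cubic Szegő equation on the line*, J. Eur. Math. Soc.
11. P. Germain, Z. Hani, L. Thomann, *On the continuous resonant equation for NLS. I. Deterministic analysis*, J. Math. Pures Appl. 105 (2016).
12. Z. Hani, *Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schrödinger equations*, Arch. Ration. Mech. Anal. 211 (2014).
13. Z. Hani, B. Pausader, N. Tzvetkov, N. Visciglia, *Modified scattering for the cubic Schrödinger equation on product spaces and applications*, Forum Math. Pi 3 (2015).
14. Z. Hani, L. Thomann, *Asymptotic behavior of the nonlinear Schrödinger equation with harmonic trapping*, Comm. Pure Appl. Math. 69 (2016).
15. R. Killip, M. Visan, *Nonlinear Schrödinger equations at critical regularity*, Clay Math. Proc. 17 (2013).
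16. H. Koch, D. Tataru, M. Visan, *Dispersive Equations and Nonlinear Waves*, Birkhäuser, 2014.
17. J.-L. Lions, E. Magenes, *Non-Homogeneous Boundary Value Problems and Applications I*, Springer, 1972, Chapter 1, §11.
18. F. Planchon, N. Tzvetkov, N. Visciglia, *Growth of Sobolev norms for 2d NLS with harmonic potential*, Rev. Mat. Iberoam. 39 (2023).
19. V. Schwinte, L. Thomann, *Growth of Sobolev norms for coupled Lowest Landau Level equations*, Pure Appl. Anal. 3 (2021).
20. Y. Song, R. Zhang, J. Zheng, *On growth of Sobolev norms for cubic Schrödinger equation with harmonic potential in dimensions $d=2,3$*, arXiv:2506.17731.
21. L. Thomann, *On multi-solitons for coupled Lowest Landau Level equations*, arXiv:2111.05035.
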